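\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\Delta}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\lm}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Alexandrov--Bol inequality beyond $8\pi$]
{Blow up with arbitrary vortex cores:\\ the Alexandrov--Bol inequality beyond $8\pi$\\ and the exact law of quantization.}
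\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Onsager description of turbulent flows, the vorticity can collapse on a regularized counter-rotating vortex with a mass which is not quantized. We determine all the masses that arise when the core of the vortex has an arbitrary shape. For a singularity of order $\al$ they fill exactly the intervals $[8\pi m,8\pi(m+\al)]$, $m\geq 1$. No boundary condition is needed and the coefficients are merely continuous. The result follows from a new sharp isoperimetric inequality, which continues the Alexandrov--Bol inequality to masses larger than $8\pi$. This inequality gives an explicit bound for the partition function in the supercritical range. It also holds for each component of the Toda system of any simple Lie algebra. We deduce mass quantization and a priori estimates for all these systems, including those of type $D_N$, $E_6$, $E_7$ and $E_8$.
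\end{abstract}

\maketitle

\section{Introduction}

In the Onsager mean field theory (\cite{clmp}), a flow in a planar domain $\Omega$ which interacts with a fixed counter-rotating vortex is described by
\begin{equation}\label{onsager}
-\D\psi=\rho=\frac{e^{\lm(\psi-G[\zeta])}}{Z}\quad\text{in }\Omega,\qquad \psi=0\quad\text{on }\pa\Omega,\qquad Z=\int_\Omega e^{\lm(\psi-G[\zeta])},
\end{equation}
see \cite{BCW1}. Here $-\lm<0$ is the inverse temperature, $G$ is the Green operator, $\zeta\geq0$ is the \emph{core} of the vortex and $\sg=\int_\Omega\zeta$ is its strength. The function $u=\log(\lm\rho)$ solves $-\D u=e^u-\lm\zeta$. We are thus led to consider sequences of solutions of
\begin{equation}\label{eq}
-\D u_n=K_ne^{u_n}-4\pi\mu_n\quad\text{in }B_1,
\end{equation}
in the sense of distributions, where $u_n,e^{u_n}\in L^1_{\rm loc}(B_1)$ and the $\mu_n$ are signed Radon measures. We assume that
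\begin{equation}\label{K}
K_n\in C^0(\overline B_1),\qquad K_n\to K>0\quad\text{uniformly},\qquad K_ne^{u_n}\wto\eta
\end{equation}
for some Radon measure $\eta$. The local mass and the local orders of the source, which we suppose finite, are
\begin{equation}\label{beta}
\beta=\eta(\{0\}),\qquad \al_\pm=\lim_{r\to0}\limsup_{n\to\infty}\mu_n^\pm(B_r).
\end{equation}

The basic question of the blow up analysis started by Brezis and Merle (\cite{bm}) is which values $\beta$ can take. If $\mu_n=0$, then $\beta$ is a multiple of $8\pi$, by the theorem of Li and Shafrir (\cite{ls}). If $\mu_n=\al\delta_0$ and $\nabla K_n$ is bounded, then $\beta$ or $\beta-8\pi\al$ is a multiple of $8\pi$ (\cite{bt,T}). When $\mu_n$ varies with $n$, a concentration-compactness theory is available (\cite{os}), but blow up need not imply concentration and the mass need not be quantized (\cite{llty,lt}).

Bartolucci, Cosentino and Wu (\cite{BCW1,BCW2}) analyzed the weight $(\eps_n^2+|x|^2)^{\al_n}$, which corresponds to
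\begin{equation}\label{core}
\mu_n=\frac{\al_n\eps_n^2}{\pi(\eps_n^2+|x|^2)^2}\,dx,\qquad \al_n=\frac{\lm_n\sg}{4\pi}\to\al,\qquad\eps_n\to0.
\end{equation}
For $\al\leq1$, with $C^1$ coefficients and bounded oscillation on $\pa B_1$, they showed that an isolated blow up point has mass in $[8\pi,8\pi(1+\al)]$, and named the phenomenon ``blow up and concentration without quantization''. In \cite{BCW2} they ask at which temperatures the vorticity can collide with the fixed vortex. Their upper bound comes from the Pohozaev identity and depends on the radial form of \eqref{core}, which is only one of many ways to regularize a point vortex.

Our first result settles the problem for the class of all cores. It shows that quantization is not lost: each multiple of $8\pi$ widens into a band, and the gaps between the bands remain forbidden.

\begin{theorem}\label{thm:bands}
Let us set
\[
\mathcal M(\al_+,\al_-)=\bigcup_{m\geq1}\big[\,8\pi(m-\al_-),\;8\pi(m+\al_+)\,\big].
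\]
\begin{itemize}
\item[(i)] If \eqref{eq}, \eqref{K}, \eqref{beta} hold and $\beta>0$, then $\beta\in\mathcal M(\al_+,\al_-)$.
\item[(ii)] Conversely, let $\al_\pm\geq0$ and $0<\beta\in\mathcal M(\al_+,\al_-)$. Then there exist smooth $u_n$ and $\mu_n$ solving \eqref{eq} with $K_n\equiv1$, such that $u_n$ is constant on $\pa B_1$ and
\[
e^{u_n}\wto\beta\delta_0,\qquad\mu_n^\pm\wto\al_\pm\delta_0\qquad\text{on }\overline B_1.
\]
If $\al_-=0$ one can take $\mu_n\geq0$.
\end{itemize}
\end{theorem}

For $\al_\pm=0$, part (i) contains the Li--Shafrir theorem. The interval found in \cite{BCW1,BCW2} is the first band. Part (ii) shows that for general cores all the other bands occur as well, even under Dirichlet conditions and however small $\al_+$ is.

The proof uses no rescaling and no selection of bubbles. It rests on an inequality which holds for every smooth function. Let $\omega\subset\R^2$ be a smooth, bounded, simply connected domain, let $u\in C^\infty(\overline\omega)$, and put
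\begin{equation}\label{data}
4\pi\mu=\D u+e^u,\qquad a_\pm=\int_\omega\mu^\pm,\qquad M=\int_\omega e^u,\qquad L=\int_{\pa\omega}e^{u/2}.
\end{equation}
The Alexandrov--Bol inequality states that
\begin{equation}\label{bol}
2L^2\geq M\big(8\pi(1-a_-)-M\big).
\end{equation}
It underlies many uniqueness and symmetry results for Liouville equations (see for example \cite{gm,suz}), but it gives no information once $M\geq8\pi$. We prove that it is the first member of an infinite family.

\begin{theorem}\label{thm:iso}
If $a_++a_-\leq1$, then for every integer $m$ we have
\begin{equation}\label{iso}
2L^2\geq\big(M-8\pi(m+a_+)\big)\big(8\pi(m+1-a_-)-M\big).
\end{equation}
The inequality is sharp. Namely, fix $m\geq1$ and any values of $a_\pm\geq0$ and $M$ for which both factors are positive. Then there is a sequence of pairs $(\omega,u)$ along which $a_\pm$ and $M$ tend to these values and \eqref{iso} becomes an equality in the limit.
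\end{theorem}

In geometric terms, a Riemannian disk with area $A$, perimeter $P$ and Gaussian curvature $\kappa$ such that $\int|\kappa-1|\leq2\pi$ satisfies
\[
P^2\geq\Big(A-4\pi m-2\int(\kappa-1)^-\Big)\Big(4\pi(m+1)-A-2\int(\kappa-1)^+\Big).
\]
For the Onsager model we obtain an explicit a priori bound above $8\pi$, together with the complete list of collision temperatures.

\begin{corollary}\label{cor:onsager}
\begin{itemize}
\item[(i)] Let $\Omega$ be smooth, bounded and simply connected, and let $0\leq\zeta\in C^\infty(\overline\Omega)$ have strength $\sg<\frac12$. If $\frac{8\pi m}{1-2\sg}<\lm<8\pi(m+1)$ for some integer $m\geq1$, then every classical solution of \eqref{onsager} satisfies
\[
Z\leq\frac{2\lm\,|\pa\Omega|^2}{\big((1-2\sg)\lm-8\pi m\big)\big(8\pi(m+1)-\lm\big)}.
\]
\item[(ii)] Suppose that a sequence of solutions of \eqref{onsager} satisfies $\zeta_n\wto\sg\delta_0$, $\rho_n\wto\delta_0$ and $\lm_n\to\lm_\infty>0$, where $0\in\Omega$. Then
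\[
(1-2\sg)\lm_\infty\leq8\pi m\leq\lm_\infty\quad\text{for some integer }m\geq1.
\]
In the unit disk every such $\lm_\infty$ occurs, for suitable smooth cores $\zeta_n\geq0$.
\end{itemize}
\end{corollary}

The argument applies without change to Toda systems. Let $\mathfrak g$ be a complex simple Lie algebra of rank $N$, with simple roots $\ga_j$, simple coroots $\ga_j^\vee$, fundamental weights $\varpi_j$, Weyl group $W$ and Cartan matrix $c_{jk}=\ga_j(\ga_k^\vee)$. Let $\fa$ be the real span of the coroots. For an $\fa$-valued function $u$ we write $u_j=\ga_j(u)$, and likewise for measures. The Toda system reads
\begin{equation}\label{toda}
-\D u_{j,n}=\frac12\sum_{k=1}^Nc_{jk}K_{k,n}e^{u_{k,n}}-4\pi\mu_{j,n}\quad\text{in }B_1,\qquad j=1,\dots,N.
\end{equation}
The factor $\frac12$ is chosen so that $N=1$ gives \eqref{eq}. The positive and negative parts of a number are now replaced by the sublinear functions
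\[
\ell_k^\pm(\xi)=\max_{w\in W}\big\{\pm\varpi_k(\xi-w\xi)\big\}\geq0,\qquad\xi\in\fa.
\]
For $N=1$ we have indeed $\ell_1^\pm(\xi)=\ga_1(\xi)^\pm$. For an $\fa$-valued measure $\mu$ we set $\ell_k^\pm(\mu)=\ell_k^\pm\big(\frac{d\mu}{d|\mu|}\big)|\mu|$. We call a sequence of measures $\nu_n$ \emph{negligible at $0$} if $\lim_{r\to0}\limsup_n|\nu_n|(B_r)=0$.

\begin{theorem}\label{thm:toda}
Let $u_n$ solve \eqref{toda} with $u_{k,n},e^{u_{k,n}}\in L^1_{\rm loc}(B_1)$. Assume that each component satisfies \eqref{K}, and let $\beta_1,\dots,\beta_N$ be the local masses at $0$.
\begin{itemize}
\item[(i)] Let $\al_k^\pm=\lim_{r\to0}\limsup_n\ell_k^\pm(\mu_n)(B_r)$. For every $k$ there is $m\in\Z$ such that
\[
8\pi(m-\al_k^-)\leq\beta_k\leq8\pi(m+\al_k^+).
\]
\item[(ii)] If $\mu_n-\al\delta_0$ is negligible at $0$ for some $\al\in\fa$, then there is $w\in W$ such that
\[
\beta_k\in8\pi\varpi_k(\al-w\al)+8\pi\Z\qquad\text{for all }k.
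\]
\end{itemize}
\end{theorem}

Quantization results of the kind (ii) were obtained through a case by case analysis of the bubbles: in \cite{jlw,lwyz} for rank two, in \cite{lyz} for $A_N$, $B_N$, $C_N$, $G_2$, and in \cite{kln} for $D_4$ and $F_4$. Those works assume differentiable coefficients and bounded boundary oscillation. As far as we know the remaining types were open.

Lastly, let $\Sigma$ be a closed orientable surface of unit area. Let $G$ be its Green operator, with values of zero mean, and let $h_k$ be smooth positive functions. Given $\lm_k>0$ and an $\fa$-valued measure $\mu$, we consider continuous solutions of
\begin{equation}\label{mf}
-\D v_j=\frac12\sum_kc_{jk}\lm_k\Big(\frac{H_ke^{v_k}}{\int_\Sigma H_ke^{v_k}}-1\Big),\qquad\int_\Sigma v_j=0,\qquad H_k=h_ke^{-4\pi G[\mu_k]}.
\end{equation}

\begin{theorem}\label{thm:compact}
\begin{itemize}
\item[(i)] Let $N=1$, $0\leq\al<1$ and $8\pi(m+\al)<\lm_1<8\pi(m+1)$ for some integer $m\geq1$. The solutions of \eqref{mf} are bounded in $L^\infty(\Sigma)$, uniformly over all measures $\mu_1\geq0$ with $\mu_1(\Sigma)\leq\al$. If $\Sigma$ has positive genus, a solution exists for each of these measures.
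\item[(ii)] Let $\mathfrak g$ be arbitrary and $\mu=\sum_{p\in\mathcal S}\al_p\delta_p$, where $\mathcal S$ is finite and $\ga_k(\al_p)>-1$ for all $k$ and $p$. Suppose that, for every $k$ and every choice of $w_p\in W$,
\[
\lm_k\notin8\pi\sum_{p\in\mathcal S}\varpi_k(\al_p-w_p\al_p)+8\pi\Z.
\]
Then the solutions of \eqref{mf} are bounded in $L^\infty(\Sigma)$.
\end{itemize}
\end{theorem}

Let us describe the method and its origins. The Liouville and Toda equations express the flatness of a unitary connection (\cite{lsav}), and a source $\mu$ appears as its curvature. The classical estimate of the holonomy by the total curvature then gives a gap in the spectrum of the covariant derivative along $\pa\omega$. We test this gap on a highest weight vector. The mean of the covariant derivative turns out to measure $M$, and its variance to measure $L^2$. Thus \eqref{iso} is an instance of the Temple--Kato inequality (\cite{kato}), in the spirit of the Hurwitz proof of the isoperimetric inequality and of the isoholonomic problem of \cite{mont}.

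Two special cases of \eqref{iso} are essentially known. For $\mu=0$ it follows from the isoperimetric inequality for closed curves on the sphere (\cite{wein}). For finitely many point sources, its limit $L\to0$ is one of the holonomy constraints of Mondello and Panov on the angles of a spherical metric (\cite{mp}). Unitary monodromy is also used in \cite{lwyz,lyz} to compute the masses of entire solutions.

We point out two things which are not proved here. Theorem \ref{thm:bands} does not tell which masses occur for one prescribed family of cores. Also, we do not claim that all the values allowed by Theorem \ref{thm:toda} are attained when $N\geq2$.

The plan of the paper is the following. Section \ref{sec:prel} collects the known results that we use. In section \ref{sec:iso} we prove Theorem \ref{thm:iso} and its version for systems. Section \ref{sec:quant} contains the proofs of Theorem \ref{thm:bands}(i) and Theorem \ref{thm:toda}, and section \ref{sec:ex} those of Theorem \ref{thm:bands}(ii) and Corollary \ref{cor:onsager}. Theorem \ref{thm:compact} is proved in section \ref{sec:compact}, apart from a Pohozaev identity which is left to the Appendix.

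\section{Preliminary results: conical metrics and holonomy.}\label{sec:prel}

With the notation \eqref{data}, the metric $\frac12e^u|dx|^2$ has area $M/2$, perimeter $L/\sqrt2$, and curvature $\kappa$ given by $(\kappa-1)\,dA=-2\pi\mu\,dx$. The Alexandrov inequality $P^2\geq A\big(4\pi-2\int(\kappa-1)^+-A\big)$ holds for every Riemannian disk (\cite{ban,bz}). Hence \eqref{bol} holds for every $u\in C^\infty(\overline\omega)$.

The next result is needed only for Theorem \ref{thm:bands}(ii).

\begin{theorem}[\cite{er,uy}]\label{thm:three}
Let $\theta_1,\theta_2,\theta_3$ be positive and not integers, and suppose that
\begin{equation}\label{uy}
\cos^2\pi\theta_1+\cos^2\pi\theta_2+\cos^2\pi\theta_3+2\cos\pi\theta_1\cos\pi\theta_2\cos\pi\theta_3<1.
\end{equation}
Then the Riemann sphere carries a conformal metric of curvature $1$ with conical singularities of angles $2\pi\theta_1,2\pi\theta_2,2\pi\theta_3$ at any three given points.
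\end{theorem}

We use the following standard facts (\cite{btd}). The Chevalley generators $E_j,F_j$ of $\mathfrak g$ satisfy
\begin{equation}\label{chev}
[\xi,E_j]=\ga_j(\xi)E_j,\qquad[\xi,F_j]=-\ga_j(\xi)F_j,\qquad[E_j,F_k]=\delta_{jk}\ga_j^\vee\qquad(\xi\in\fa).
\end{equation}
The compact real form $\mathfrak k$ contains $i\fa$ and the elements $zE_j-\bar zF_j$, $z\in\mathbb C$. Let $\cG$ be the compact simply connected group with Lie algebra $\mathfrak k$.
\begin{itemize}
\item[(L1)] For each $k$ there is a unitary representation $V_k$ of $\cG$ in which $F_j=E_j^*$, with a unit vector $e_k$ such that $E_je_k=0$ for all $j$ and $\xi e_k=\varpi_k(\xi)e_k$ for $\xi\in\fa$. Its weights lie in the convex hull of $W\varpi_k$. Hence $\xi\in\fa$ acts as a Hermitian operator with
\[
\varpi_k(\xi)-\ell_k^+(\xi)\leq\xi\leq\varpi_k(\xi)+\ell_k^-(\xi).
\]
\item[(L2)] For $\xi,\xi'\in\fa$, the elements $e^{2\pi i\xi}$ and $e^{2\pi i\xi'}$ are conjugate in $\cG$ if and only if $\xi'\in W\xi+\sum_j\Z\ga_j^\vee$.
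\end{itemize}
A reader interested only in the scalar equation may take $\cG=SU(2)$, $V_1=\mathbb C^2$, $\ga_1^\vee=\big(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\big)$, $E_1=\big(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\big)$ and $e_1=\big(\begin{smallmatrix}1\\0\end{smallmatrix}\big)$, and identify a number $u$ with $\frac u2\ga_1^\vee$.

Let $\cA$ be a smooth $\mathfrak k$-valued $1$-form and let $z(t)$, $0\leq t\leq1$, be a closed curve $\Gamma$. The holonomy $\Hol(\Gamma)\in\cG$ is $Y(1)$, where $\dot Y=-\cA(\dot z)Y$ and $Y(0)=1$. All boundaries are oriented counterclockwise. The following lemma is a form of the non-abelian Stokes theorem.

\begin{lemma}\label{lem:hol}
Suppose that $d\cA+\cA\wedge\cA=2\pi i\,\mu\,dx_1\wedge dx_2$ on $\overline\omega$, and fix a unitary representation of $\cG$.
\begin{itemize}
\item[(a)] Let $p_\pm$ be continuous real functions with $p_-\leq\mu\leq p_+$, and let $P_\pm=\int_\omega p_\pm$. If $e^{-2\pi i\tau}$ is an eigenvalue of $\Hol(\pa\omega)$, then $\tau\in[P_-,P_+]+\Z$.
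\item[(b)] If $\omega=B_R$ and $0<s<R$, then there is $g\in\cG$ such that
\[
\|\Hol(\pa B_R)-g\Hol(\pa B_s)g^{-1}\|\leq2\pi\int_{B_R\setminus B_s}\|\mu\|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Pulling back by an orientation preserving diffeomorphism multiplies $\mu$ and $p_\pm$ by the Jacobian. So we may assume that $\omega=B_R$ in (a) too. In polar coordinates, let $T(r,\theta)\in\cG$ solve $\pa_rT=-\cA_rT$ with $T(0,\theta)=1$, and define a Hermitian operator $\Phi$ by
\[
i\Phi=T^{-1}\cA_\theta T+T^{-1}\pa_\theta T.
\]
Then $\Phi(0,\theta)=0$ and $i\pa_r\Phi=T^{-1}(\pa_r\cA_\theta-\pa_\theta\cA_r+[\cA_r,\cA_\theta])T$, that is,
\begin{equation}\label{radial}
\pa_r\Phi=2\pi r\,T^{-1}\mu T.
\end{equation}
Moreover $\Hol(\pa B_r)$ is conjugate to $Y_r(2\pi)$, where $\pa_\theta Y_r=-i\Phi(r,\theta)Y_r$ and $Y_r(0)=1$. Since $\|\pa_\theta(Y_s^{-1}Y_R)\|=\|\Phi(R,\theta)-\Phi(s,\theta)\|$, (b) follows from \eqref{radial}.

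To prove (a), put $b_\pm(\theta)=2\pi\int_0^Rp_\pm\,r\,dr$. By \eqref{radial}, $b_-\leq\Phi(R,\cdot)\leq b_+$. Let $y$ be a unit vector with $Y_R(2\pi)y=e^{-2\pi i\tau}y$. The curve
\[
\theta\mapsto\exp\Big(\frac i2\int_0^\theta(b_++b_-)\Big)Y_R(\theta)y
\]
lies on the unit sphere and has speed at most $\frac12(b_+-b_-)$. Hence its length is at most $\pi(P_+-P_-)$. It joins $y$ to $e^{2\pi i(\bar P-\tau)}y$, where $\bar P=\frac12(P_++P_-)$. The spherical distance between these two points is $2\pi\dist(\bar P-\tau,\Z)$. Therefore $\dist(\bar P-\tau,\Z)\leq\frac12(P_+-P_-)$, as claimed.
\end{proof}

\section{The Alexandrov--Bol inequality beyond $8\pi$.}\label{sec:iso}

We prove the inequality directly for systems. The case $N=1$ is the first assertion of Theorem \ref{thm:iso}.

\begin{theorem}\label{thm:isotoda}
Let $\omega$ be a smooth, bounded, simply connected domain and let $u\in C^\infty(\overline\omega;\fa)$. Fix $k$ and put
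\[
4\pi\mu=\D u+\frac12\sum_je^{u_j}\ga_j^\vee,\qquad a_\pm=\int_\omega\ell_k^\pm(\mu),\qquad M=\int_\omega e^{u_k},\qquad L=\int_{\pa\omega}e^{u_k/2}.
\]
If $a_++a_-\leq1$, then \eqref{iso} holds for every integer $m$.
\end{theorem}

\begin{proof}
\emph{Step 1: the connection.} With $z=x_1+ix_2$, consider the $\mathfrak k$-valued form
\begin{equation}\label{conn}
\cA=\frac12\big(\pa_zu\,dz-\pa_{\bar z}u\,d\bar z\big)+\frac1{\sqrt8}\sum_je^{u_j/2}\big(E_j\,dz-F_j\,d\bar z\big).
\end{equation}
We compute $\pa_z\cA_{\bar z}-\pa_{\bar z}\cA_z+[\cA_z,\cA_{\bar z}]$ by means of \eqref{chev}. The coefficient of $E_j$ is a multiple of $-\pa_{\bar z}(e^{u_j/2})+\frac12e^{u_j/2}\pa_{\bar z}u_j=0$, and that of $F_j$ vanishes in the same way. What remains is
\[
-\pa_z\pa_{\bar z}u-\frac18\sum_je^{u_j}\ga_j^\vee=-\pi\mu.
\]
Since $dz\wedge d\bar z=-2i\,dx_1\wedge dx_2$, we find that
\[
d\cA+\cA\wedge\cA=2\pi i\,\mu\,dx_1\wedge dx_2.
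\]
Note also that along $\pa\omega$ the first term of \eqref{conn} equals $\frac i2\pa_\nu u\,ds$, where $\nu$ is the outer normal.

\emph{Step 2: a spectral gap.} Parametrize $\pa\omega$ by $z(t)$, $t\in\R/\Z$, in such a way that $e^{u_k/2}|\dot z|\equiv L$. The operator
\[
\cD=\frac1{2\pi i}\Big(\frac d{dt}+\cA(\dot z)\Big)
\]
is self-adjoint on $L^2(\R/\Z;V_k)$ and has compact resolvent. If $\cD f=\tau f$ with $f\neq0$, then $e^{-2\pi i\tau t}f$ is parallel, so $e^{-2\pi i\tau}$ is an eigenvalue of $\Hol(\pa\omega)$. By (L1) and Lemma \ref{lem:hol}(a), the spectrum of $\cD$ lies in $[P_-,P_+]+\Z$, where
\[
P_-=\int_\omega\varpi_k(\mu)-a_+,\qquad P_+=\int_\omega\varpi_k(\mu)+a_-.
\]
By assumption $P_+\leq P_-+1$, and there is no eigenvalue strictly between these two numbers. Expanding in eigenfunctions, we get
\begin{equation}\label{temple}
\big\langle(\cD-P_+)f,(\cD-P_--1)f\big\rangle_{L^2}\geq0\qquad\text{for all smooth periodic }f.
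\end{equation}

\emph{Step 3: the test function.} Let $q(t)=\frac1{4\pi}\varpi_k(\pa_\nu u)|\dot z|$. Since $\varpi_k(\ga_j^\vee)=\delta_{jk}$, the divergence theorem gives
\[
\int_0^1q\,dt=\int_\omega\varpi_k(\mu)-\frac M{8\pi}.
\]
Let us define
\[
\Theta=m+1+\int_0^1q\,dt,\qquad\varphi(t)=\exp\Big(2\pi i\int_0^t(\Theta-q)\Big),\qquad f=\varphi\,e_k.
\]
The function $f$ is periodic because $m$ is an integer. We have $E_je_k=0$, and hence $|F_je_k|^2=\langle[E_j,F_j]e_k,e_k\rangle=\delta_{jk}$ and $F_ke_k\perp e_k$. Therefore
\[
\cD f=\Theta f+f^\perp,\qquad f^\perp=-\frac{e^{u_k/2}\,\dot{\bar z}\,\varphi}{2\pi i\sqrt8}\,F_ke_k,
\]
where $f^\perp$ is pointwise orthogonal to $f$ and $|f^\perp|^2\equiv L^2/(32\pi^2)$. Thus \eqref{temple} becomes
\[
\frac{L^2}{32\pi^2}\geq(P_-+1-\Theta)(\Theta-P_+)=\Big(\frac M{8\pi}-m-a_+\Big)\Big(m+1-a_--\frac M{8\pi}\Big).
\]
Multiplying by $64\pi^2$ we obtain \eqref{iso}.
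\end{proof}

\begin{proof}[The proof of the sharpness in Theorem \ref{thm:iso}]
Let $d=1-a_+-a_-\in(0,1]$ and choose $s\in(0,\pi)$ so that
\begin{equation}\label{factors}
M-8\pi(m+a_+)=4\pi d(1-\cos s),\qquad 8\pi(m+1-a_-)-M=4\pi d(1+\cos s).
\end{equation}
Let $C(\theta,s)$ be the spherical cone with metric $dr^2+\sin^2r\,d\phi^2$, where $0\leq r\leq s$ and $\phi\in\R/2\pi\theta\Z$. Its area is $2\pi\theta(1-\cos s)$ and its perimeter is $2\pi\theta\sin s$. If $C(\theta,s)$ and $C(\theta',\pi-s)$ are glued isometrically along boundary arcs, then near the interior of the arc they fit together like complementary caps of the unit sphere.

Consider the chain $X_0,Y_1,X_1,\dots,Y_m,X_m$, where
\[
X_j=C(1,s),\quad Y_j=C(1,\pi-s)\quad(j<m),\qquad X_m=C(1-a_-,s),\quad Y_m=C(1+a_+,\pi-s).
\]
We divide the boundary of each piece into a left and a right arc. In units of $2\pi\sin s$, their lengths are
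\[
X_j:\ \big(\tfrac d2,1-\tfrac d2\big),\qquad Y_j:\ \big(1-\tfrac d2,\tfrac d2\big),\qquad Y_m:\ \big(1-\tfrac d2,\tfrac d2+a_+\big),\qquad X_m:\ \big(\tfrac d2+a_+,\tfrac d2\big),
\]
where $j<m$. We glue the right arc of each piece to the left arc of the next one.

The result is a closed disk with two boundary corners. It has curvature $1$, apart from two interior conical points of angles $2\pi(1+a_+)$ and $2\pi(1-a_-)$. Its perimeter is $2\pi d\sin s$ and its area is
\[
2\pi(m+1-a_-)(1-\cos s)+2\pi(m+a_+)(1+\cos s)=\frac M2.
\]
By uniformization, its interior is a planar domain with a metric $\frac12e^u|dx|^2$, where $\D u+e^u=4\pi(a_+\delta_{p}-a_-\delta_{p'})$ and $p\neq p'$. In this normalization $2L^2=16\pi^2d^2\sin^2s$, which is the product of the two numbers in \eqref{factors}. So equality holds in \eqref{iso}. To obtain smooth examples, exhaust the disk by smooth subdomains whose perimeters converge to its perimeter, and mollify $u$ on each of them.
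\end{proof}

\section{Blow up analysis: mass quantization for arbitrary sources.}\label{sec:quant}

We work under the assumptions of Theorem \ref{thm:toda} and write
\[
M_{k,n}(r)=\int_{B_r}e^{u_{k,n}},\qquad L_{k,n}(r)=\int_{\pa B_r}e^{u_{k,n}/2}.
\]
Since arbitrary sources are allowed, the oscillation of the coefficients can be treated as part of the source.

\begin{lemma}\label{lem:red}
In the proof of Theorem \ref{thm:toda} we may assume that $K_{k,n}\equiv1$, that $u_n$ is smooth in a fixed neighborhood of $0$, and that there are radii $R_n\to0$ such that
\begin{equation}\label{outer}
M_{k,n}(R_n)\to\beta_k,\qquad L_{k,n}(R_n)\to0\qquad\text{for all }k.
\end{equation}
This reduction leaves $\beta_k$ unchanged and does not increase $\al_k^\pm$. In case (ii) we may also assume that there are radii $s_n<R_n$ such that
\begin{equation}\label{inner}
M_{k,n}(s_n)\to0,\qquad L_{k,n}(s_n)\to0,\qquad\mu_n(B_{s_n})\to\al,\qquad|\mu_n|(B_{R_n}\setminus B_{s_n})\to0.
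\end{equation}
\end{lemma}

\begin{proof}
After adding a constant vector to $u_n$, we have $K_k(0)=1$ for all $k$. The measures $e^{u_{k,n}}dx$ converge weakly, and their limits have mass $\beta_k$ at $0$. By \eqref{K}, the sequence $(K_{k,n}-1)e^{u_{k,n}}$ is negligible at $0$. Moving these terms into $\mu_n$, we obtain $K_{k,n}\equiv1$.

Choose $r_n\to0$ so fast that $M_{k,n}(2r_n)\to0$ for all $k$. Let $J_\eps$ be a standard mollifier supported in $B_\eps$. For fixed $n$, the Jensen inequality gives $e^{J_\eps*u_{k,n}}\leq J_\eps*e^{u_{k,n}}$. As $\eps\to0$ both sides tend to $e^{u_{k,n}}$ almost everywhere, and the right hand side converges in $L^1_{\rm loc}$. Hence so does the left hand side.

We replace $u_n$ by $J_{\eps_n}*u_n$, with $\eps_n<r_n$ small enough. This changes $e^{u_{k,n}}$ by $o(1)$ in $L^1(B_{1/2})$, and the new source is $J_{\eps_n}*\mu_n+o(1)$ in $L^1(B_{1/2})$. By sublinearity $\ell_k^\pm(J_\eps*\mu_n)\leq J_\eps*\ell_k^\pm(\mu_n)$, so $\al_k^\pm$ does not increase.

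If $t_n\to0$ slowly enough, then $t_n>2r_n$ and both $M_{k,n}(t_n)$ and $M_{k,n}(2t_n)$ tend to $\beta_k$. By the Cauchy--Schwarz inequality,
\[
\int_t^{2t}\sum_kL_{k,n}(r)^2\,\frac{dr}r\leq2\pi\sum_k\big(M_{k,n}(2t)-M_{k,n}(t)\big).
\]
The right hand side tends to $0$ for $t=t_n$ and for $t=r_n$. This yields $R_n\in(t_n,2t_n)$ satisfying \eqref{outer}, and $s_n\in(r_n,2r_n)$ satisfying the first two conditions in \eqref{inner}. In case (ii) the new source is $\al J_{\eps_n}$ plus a sequence which is negligible at $0$. This gives the last two conditions.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:toda}]
(i) If the conclusion fails, then there is an integer $m$ such that
\[
8\pi(m+\al_k^+)<\beta_k<8\pi(m+1-\al_k^-).
\]
In particular $\al_k^++\al_k^-<1$. Let $a_{\pm,n}=\int_{B_{R_n}}\ell_k^\pm(\mu_n)$, so that $\limsup_na_{\pm,n}\leq\al_k^\pm$. For large $n$ we can therefore apply Theorem \ref{thm:isotoda} on $B_{R_n}$. By \eqref{outer}, both factors on the right hand side of \eqref{iso} are bounded below by a positive constant, while the left hand side tends to $0$. This is a contradiction.

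(ii) Fix a faithful unitary representation of $\cG$, and let $\Hol_n$ be the holonomy of the connection \eqref{conn} associated with $u_n$. The first term of \eqref{conn} takes values in the abelian algebra $i\fa$. The second one has $L^1$ norm $O(\sum_kL_{k,n}(r))$ on $\pa B_r$. Hence, by the Duhamel formula and the divergence theorem,
\[
\Hol_n(\pa B_r)=\exp\Big(-2\pi i\Big[\mu_n(B_r)-\sum_k\frac{M_{k,n}(r)}{8\pi}\ga_k^\vee\Big]\Big)+O\Big(\sum_kL_{k,n}(r)\Big).
\]
Put $\xi=\sum_k\frac{\beta_k}{8\pi}\ga_k^\vee$. From \eqref{outer} and \eqref{inner} we get
\[
\Hol_n(\pa B_{s_n})\to e^{-2\pi i\al},\qquad\Hol_n(\pa B_{R_n})\to e^{-2\pi i(\al-\xi)}.
\]
By Lemma \ref{lem:hol}(b), \eqref{inner} and the compactness of $\cG$, the two limits are conjugate. By (L2) there is $w\in W$ such that $\xi\in\al-w\al+\sum_j\Z\ga_j^\vee$. It remains to apply $\varpi_k$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:bands}(i)]
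By Theorem \ref{thm:toda}(i) with $N=1$, we have $\beta\in[8\pi(m-\al_-),8\pi(m+\al_+)]$ for some $m\in\Z$. Applying \eqref{bol} on $B_{R_n}$, and using \eqref{outer} and $\beta>0$, we also find $\beta\geq8\pi(1-\al_-)$. So if $m\leq0$ we may replace $m$ by $1$.
\end{proof}

\begin{remark}
Theorem \ref{thm:bands}(i) remains true if $K_n$ is replaced by $K_n|P_n|^2$ in \eqref{eq} and in the definition of $\eta$, where the $P_n\not\equiv0$ are arbitrary holomorphic functions. Indeed, \eqref{iso} holds with $|P|^2e^u$ in place of $e^u$ whenever $P\neq0$ on $\pa\omega$: it suffices to replace $E_1,F_1$ by $PE_1,\overline PF_1$ in \eqref{conn}. The same is true of \eqref{bol}, as one sees by applying it to $u+\log(|P|^2+\eps)$. The radii in Lemma \ref{lem:red} can be chosen to avoid the zeros of $P_n$. Thus collapsing point sources of positive integer order, as in \cite{llty}, do not widen the bands, whatever their number.
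\end{remark}

\begin{remark}
Gaps persist for coefficients which are only bounded and close enough to a constant. Let $\mu_n=0$, $0<a\leq K_n\leq b$ and $\beta>0$. With $c=\frac{2ab}{a+b}$ we have $|K_n-c|\leq\frac{b-a}{b+a}K_n$. Apply Theorem \ref{thm:bands}(i) with coefficient $c$ and source $\frac1{4\pi}(c-K_n)e^{u_n}$, along a subsequence for which all the measures involved converge. This gives $|\beta-8\pi m|\leq\frac{b-a}{b+a}\beta$ for some $m\geq1$, that is,
\[
4\pi m\big(1+\tfrac ab\big)\leq\beta\leq4\pi m\big(1+\tfrac ba\big).
\]
These bounds are not claimed to be optimal. See \cite{cl1} for the sharp minimal mass.
\end{remark}

\section{Every mass in the bands is attained.}\label{sec:ex}

The examples are built from two equal point vortices which collapse at the origin.

\begin{proof}[The proof of Theorem \ref{thm:bands}(ii)]
By a diagonal argument, the set of triples $(\al_+,\al_-,\beta)$ which are attained is closed. The same is true of the set of triples attained with $\mu_n\geq0$. So we may assume that $\al_++\al_->0$ and
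\[
\beta=8\pi(m+\tau),\qquad m\geq1,\qquad 0<|\tau|<1,\qquad-\al_-<\tau<\al_+.
\]
Choose $b\in(-\al_-,\al_+)$ with the sign of $\tau$, such that $|\tau|<|b|<1$ and $b\neq2\tau$.

\emph{Step 1: an entire solution.} Let $\theta_1=\theta_2=1+\frac b2$ and $\theta_3=2m-1+(2\tau-b)$. Since $0<|2\tau-b|<|b|<1$, these numbers are positive and are not integers. The left hand side of \eqref{uy} minus $1$ equals
\[
(1+\cos\pi\theta_3)\big(\cos\pi b-\cos\pi(2\tau-b)\big)<0.
\]
We apply Theorem \ref{thm:three} at the points $1,-1,\infty$ and write the metric as $\frac12e^U|dx|^2$. Then
\[
-\D U=e^U-2\pi b(\delta_1+\delta_{-1})\quad\text{in }\R^2,
\]
and $U+2(1+\theta_3)\log|x|$ has a finite limit at infinity. By the Gauss--Bonnet formula,
\[
\int_{\R^2}e^U=4\pi(b+1+\theta_3)=\beta.
\]

\emph{Step 2: smoothing the cores.} Let $t_0$ be large. If $b>0$, let $\chi$ be a smooth convex function with $\chi(t)=t$ for $t\geq-t_0$, which is constant for $t\leq-t_0-1$. If $b<0$, let $\chi$ be smooth and concave, with $\chi(t)=t$ for $t\leq t_0$, and constant for $t\geq t_0+1$. Let $\widetilde U=\chi(U)$ in two fixed small disks around $\pm1$, and $\widetilde U=U$ elsewhere.

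Then $\widetilde U$ is smooth. The function $\D\widetilde U+e^{\widetilde U}$ vanishes outside the two disks, and inside them it equals
\[
\chi''(U)|\nabla U|^2+\big(e^{\chi(U)}-\chi'(U)e^U\big).
\]
As $t_0\to\infty$, both the term in parentheses and $e^{\widetilde U}-e^U$ tend to $0$ in $L^1$. The first term has the sign of $b$, and its integral tends to $4\pi b$ by the divergence theorem. If $b>0$, then $\chi(t)\geq t$ and $0\leq\chi'\leq1$, so $\D\widetilde U+e^{\widetilde U}\geq0$.

\emph{Step 3: the remaining strength and the boundary values.} Put $U_\eps(x)=\widetilde U(x/\eps)-2\log\eps$. As $\eps\to0$, $e^{U_\eps}\to0$ uniformly away from the origin. By the behavior of $U$ at infinity and elliptic estimates, the function
\[
g_\eps(\theta)=\max_{\pa B_1}U_\eps-U_\eps(e^{i\theta})\geq0
\]
tends to $0$ in $C^2$. Fix a smooth function $\psi(r)$ with $\psi=0$ on $[0,\frac12]$, $\psi(1)=1$ and $\psi'''\geq0$. Then $\psi'\geq0$ and $\psi''\geq\psi\geq0$. Hence
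\[
w_\eps(r,\theta)=\psi(r)\big(g_\eps(\theta)+4\|g_\eps''\|_\infty\big)
\]
is nonnegative and subharmonic, and tends to $0$ in $C^2(\overline B_1)$.

Given a small $\delta>0$, let $\phi$ be a smooth radial function which vanishes near $0$, such that $\D\phi$ is supported in $B_\delta$ and $\int(\D\phi)^\pm=4\pi(\al_\pm-b^\pm)$. The function $u=U_\eps+\phi+w_\eps$ is constant on $\pa B_1$ and solves \eqref{eq} with $K\equiv1$ and
\[
4\pi\mu=\big(\D U_\eps+e^{U_\eps}\big)+\D\phi+\D w_\eps+\big(e^{\phi+w_\eps}-1\big)e^{U_\eps}.
\]
For small $\eps$ the first two terms have disjoint supports, and the last two tend to $0$ in $L^1(B_1)$ as $\eps\to0$. Letting $t_0\to\infty$ and $\delta\to0$, with $\eps$ small enough in terms of both, we obtain the required sequence. If $\al_-=0$, then $b>0$ and $\phi\geq0$ is subharmonic, so all four terms are nonnegative.
\end{proof}

\begin{proof}[The proof of Corollary \ref{cor:onsager}]
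The function $u=\log(\lm\rho)$ satisfies $\D u+e^u=\lm\zeta$, and $e^u=\lm/Z$ on $\pa\Omega$. So with $\omega=\Omega$ in \eqref{data} we have
\[
M=\lm,\qquad8\pi a_+=2\sg\lm,\qquad a_-=0,\qquad L^2=\frac\lm Z|\pa\Omega|^2.
\]
The assumptions of (i) imply $2\sg\lm<\lm-8\pi m<8\pi$, that is, $a_+<1$. Thus (i) is just \eqref{iso}.

The first part of (ii) is Theorem \ref{thm:bands}(i) with $\beta=\lm_\infty$, $\al_+=\frac{\lm_\infty\sg}{4\pi}$ and $\al_-=0$. For the converse, take $u_n$ and $\mu_n\geq0$ from Theorem \ref{thm:bands}(ii), and put $\lm_n=\int_{B_1}e^{u_n}$, $\rho_n=e^{u_n}/\lm_n$ and $\zeta_n=4\pi\mu_n/\lm_n$. The function $u_n-\lm_nG[\rho_n-\zeta_n]$ is harmonic and constant on $\pa B_1$, hence constant. Therefore $\psi_n=G[\rho_n]$ solves \eqref{onsager}.
\end{proof}

\section{The proof of Theorem \ref{thm:compact}}\label{sec:compact}

We treat the two cases together. Let $v_n$ be a sequence of solutions of \eqref{mf} with sources $\mu_n$, where $\mu_n=\mu$ in case (ii). It is enough to find a subsequence which is bounded in $L^\infty(\Sigma)$. Put
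\[
Z_{k,n}=\int_\Sigma H_{k,n}e^{v_{k,n}},\qquad f_{k,n}=\lm_k\frac{H_{k,n}e^{v_{k,n}}}{Z_{k,n}},
\]
so that $v_{j,n}=\frac12\sum_kc_{jk}G[f_{k,n}]$. By the Jensen inequality, $Z_{k,n}\geq c>0$. The weights $H_{k,n}$ are bounded in $L^s(\Sigma)$ for some $s>1$. In case (i) this holds because the Green function is bounded below, and in case (ii) because $\ga_k(\al_p)>-1$. Along a subsequence, $f_{k,n}\wto\eta_k$, $\mu_n\wto\mu$, and the corresponding Green potentials converge almost everywhere.

In isothermal coordinates around any point $p$, the functions
\[
u_{k,n}=v_{k,n}-4\pi G[\mu_{k,n}]+\log(\lm_k/Z_{k,n})
\]
solve \eqref{toda}, with fixed smooth positive coefficients and with source $\mu_n$ plus a bounded density. Let $\beta_k(p)=\eta_k(\{p\})$. In case (i), Theorem \ref{thm:bands} shows that either $\beta_1(p)=0$ or
\begin{equation}\label{loc1}
8\pi m_p\leq\beta_1(p)\leq8\pi\big(m_p+\mu_1(\{p\})\big)\quad\text{for some integer }m_p\geq1.
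\end{equation}
In case (ii), Theorem \ref{thm:toda} gives
\begin{equation}\label{loc2}
\beta_k(p)\in8\pi\varpi_k(\al_p-w_p\al_p)+8\pi\Z,
\end{equation}
where $\al_p=0$ for $p\notin\mathcal S$. In both cases the set $\mathcal B$ of points at which some $\beta_k(p)$ is positive is finite.

Let $p\notin\mathcal B$ and $q<\infty$. By the Brezis--Merle inequality (\cite[Theorem 1]{bm}), $e^{v_{k,n}}$ is bounded in $L^q$ on a small neighborhood of $p$. Hence
\begin{equation}\label{Ls}
H_{k,n}e^{v_{k,n}}\ \text{ is bounded in }L^{s'}_{\rm loc}(\Sigma\setminus\mathcal B)\ \text{ for some }s'>1.
\end{equation}
If $\mathcal B$ is empty, this bounds $v_n$ in $L^\infty(\Sigma)$. So let us suppose that there is a point $p\in\mathcal B$.

Assume first that $Z_{k,n}\to\infty$ along a subsequence, for some $k$. By \eqref{Ls}, $\eta_k$ is supported in $\mathcal B$, so $\lm_k$ is the sum of the local masses $\beta_k$. By \eqref{loc1} or \eqref{loc2}, this contradicts the assumption on $\lm_k$.

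Therefore all the $Z_{k,n}$ are bounded. By the Fatou lemma, the exponential of
\[
\frac12\sum_kc_{jk}G[\eta_k]-4\pi G[\mu_j]
\]
is integrable for each $j$. Write $\beta_k=\beta_k(p)$ and $\al_j=\mu_j(\{p\})$. The mean of this function on the circle of radius $r$ around $p$ is $\big(\frac1{4\pi}\sum_kc_{jk}\beta_k-2\al_j+o(1)\big)\log\frac1r$. The Jensen inequality then forces
\begin{equation}\label{slow}
\frac1{8\pi}\sum_kc_{jk}\beta_k\leq1+\al_j\qquad\text{for all }j.
\end{equation}
In case (i) this says that $\beta_1\leq4\pi(1+\al)<8\pi$, contrary to \eqref{loc1}.

In case (ii), let $d_j>0$ be such that the matrix $(d_jc_{jk})$ is symmetric. In the Appendix we prove the Pohozaev identity
\begin{equation}\label{poho}
2\sum_jd_j(1+\al_j)\beta_j=\frac1{8\pi}\sum_{j,k}d_jc_{jk}\beta_j\beta_k.
\end{equation}
We conclude as in \cite{batman}. The left hand side of \eqref{poho} is positive, while by \eqref{slow} the right hand side is at most half of it. This contradiction shows that $\mathcal B$ is empty, and proves the a priori bounds.

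It remains to prove the existence statement in (i). The bound is uniform along the homotopy $t\mu_1$, $0\leq t\leq1$. So the Leray--Schauder degree of \eqref{mf} is the same as for $\mu_1=0$. By \cite{cl2} this degree is $\binom{m-\chi(\Sigma)}{m}$, which is not zero when $\chi(\Sigma)\leq0$.\qed

\section{Appendix}

\subsection{The proof of \eqref{poho}}
We use the well known symmetrization of the Green kernel, see for example \cite{suzbook}. Take isothermal coordinates on a small disk $D$ centered at $p=0$. The Euclidean density of $f_{j,n}$ is a constant multiple of $\widetilde K_j|x|^{2\al_j}e^{v_{j,n}}$, with $\widetilde K_j$ smooth and positive. We denote it again by $f_{j,n}$. Moreover,
\[
v_{j,n}(x)=-\frac1{4\pi}\sum_kc_{jk}\int_D\log|x-y|\,f_{k,n}(y)\,dy+R_{j,n}(x),
\]
where $\nabla R_{j,n}$ is uniformly bounded near $0$.

Let $X(x)=\chi(|x|/r)\,x$, where $\chi$ is smooth, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Since $\al_j>-1$, we have $f_{j,n}X\in W^{1,1}$ and $\int\operatorname{div}(f_{j,n}X)=0$. We multiply this identity by $d_j$, sum over $j$, and use the symmetry of $d_jc_{jk}$. This gives
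\[
\sum_jd_j\int_Df_{j,n}\Big(\operatorname{div}X+2\al_j\frac{X\cdot x}{|x|^2}\Big)+O(r)=\frac1{8\pi}\sum_{j,k}d_jc_{jk}\iint_{D\times D}\Lambda_r(x,y)f_{j,n}(x)f_{k,n}(y),
\]
where $O(r)$ is uniform in $n$ and
\[
\Lambda_r(x,y)=\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}.
\]
The factor in parentheses is bounded independently of $r$, equals $2(1+\al_j)$ on $B_r$, and vanishes outside $B_{2r}$. The kernel $\Lambda_r$ equals $1$ on $B_r\times B_r$, and elsewhere $|\Lambda_r|\leq Cr/\max\{|x|,|y|\}\leq C$. Letting $n\to\infty$ and then $r\to0$, dominated convergence shows that only the atoms at the origin contribute. This is \eqref{poho}.\qed

\end{document}
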